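\documentclass[12pt]{amsart}
\usepackage{enumerate,amssymb,geometry}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\SH}{SH}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\kt}{k(\!(t)\!)}
\newcommand{\red}[1]{\widetilde{#1}}

\newtheorem{maintheorem}{Theorem}[section]
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
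\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{abstract}
Let $k$ be a number field and $l$ a prime number. We construct automorphisms of order $l$ of affine spaces over $k$ with each of the following properties:

--- There is a fixed point over $\kt$, hence over every completion of $k$, but there is none over $k$.

--- The rational fixed points are the rational points of $Y\times\Aa^d$, where $Y$ is an arbitrary affine variety given in advance.

We do so by proving a motivic converse to Smith's theory, and applying it to varieties fibred over a fake projective plane. The application uses the recent proof of Bloch's conjecture.
\end{abstract}
\title[Diophantine equations as fixed point problems]{Diophantine equations as fixed point problems on the affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

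\section{Introduction}
In \cite{Serre}, Serre raises the following problem.\\

\emph{Does a finite $l$-group acting on $\Aa^n$, over a field $k$ of characteristic other than $l$, always have a fixed point with coordinates in $k$?}\\

By Smith's theory, the fixed locus is a smooth variety whose geometric \'etale cohomology modulo $l$ is that of a point. A rational fixed point is known to exist in the following situations.
\begin{itemize}
\item $k$ is finite or algebraically closed \cite{Serre}.
\item $k$ is separably closed, or $\mathbb{R}$, or a henselian field of a suitable type; or $k$ is arbitrary and $n\leq 2$ \cite{EN}.
\item $k$ is pseudo algebraically closed, or $q$-special with $q$ invertible in $k$; or $k$ is perfect and fertile and $n=3$ \cite{Haution}.
\end{itemize}
In characteristic zero, Haution \cite{Haution} moreover finds a zero-cycle of degree one on every such fixed locus, and a $\kt$-point when $n=3$. Non-linearisable actions of $\Zz/l$ over $\mathbb{C}$ arise from the recent counterexamples to cancellation \cite{OAI-cancel,ADWW}, but their fixed loci are stably isomorphic to affine spaces.\\

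We show that over number fields the answer is negative, and remains so even when one is given a fixed $\kt$-point.

\begin{maintheorem}
\label{th:1}
Let $k$ be a number field and $l$ a prime number. For some $n$, there is an action of $\Zz/l$ on $\Aa^n$ over $k$ which fixes a $\kt$-point, and fixes no $k$-point.
\end{maintheorem}

Every smooth compactification of this fixed locus has a rational point, and the fixed locus has points in every fertile field containing $k$, in particular in every completion (see \cite[\S4]{Haution}). Thus fixed points violate the Hasse principle, and no obstruction computed on a compactification, such as the Brauer--Manin or the descent obstruction, accounts for it. In fact, rational fixed points are as complicated as rational points of arbitrary varieties:

\begin{maintheorem}
\label{th:2}
Let $k$ be a number field and $l$ a prime number. There are an integer $n$ and a linear subspace $P\subset k^n$ with the following property. For every closed subvariety $Y\subset\Aa^r$, one can compute from the equations of $Y$ an action of $\Zz/l$ on $\Aa^r\times\Aa^n$ whose set of $k$-rational fixed points is $Y(k)\times P$.
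\end{maintheorem}

Deciding whether a polynomial involution has a rational fixed point is therefore equivalent to Hilbert's tenth problem over $k$. For $k=\Qq$, that problem is undecidable according to \cite{OAI-H10}.\\

The main tool is a converse to Smith's theory, whose topological model is the theorem of Jones \cite{Jones}. Call a smooth variety \emph{$l$-acyclic} if its reduced Voevodsky motive with coefficients in $\Zz/l$ vanishes.

\begin{maintheorem}
\label{th:3}
Let $k$ be a field of characteristic zero and finite $2$-cohomological dimension, containing the $l$-th roots of unity. Every $l$-acyclic smooth affine variety with a rational point is a retract of the fixed locus of an action of $\Zz/l$ on an affine space, and is stably birational to that fixed locus.
\end{maintheorem}

We prove a stronger statement (Theorem~\ref{th:converse}), in which the rational point is replaced by suitable closed points. To deduce Theorem~\ref{th:1}, we construct an $l$-acyclic variety over a fake projective plane. Its rational points lie in finitely many fibres, and we modify it there until none is left.

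This step uses Bloch's conjecture for a single surface, chosen according to the parity of $l$. The conjecture is the main theorem of the preprint \cite{OAI-Bloch}; a proof had also been announced by Guletski\u{\i} \cite{Gul}. It enters only in Proposition~\ref{prop:fake}. Theorems~\ref{th:1} and~\ref{th:2} depend on it, while Theorem~\ref{th:3} does not. Our arguments give no explicit value for $n$.\\

Several of the techniques are borrowed. The modifications of \S\ref{sect:mod} are a version in higher codimension of those of Kaliman--Zaidenberg \cite{KZ} and Asanuma \cite{Asa99}; for their homotopical meaning see \cite{ADO,ADWW}. The arguments of \S\ref{sect:naive} adapt those of Quillen \cite{Quillen} and Suslin \cite{Suslin} to the framework of Asok--Hoyois--Wendt \cite{AHW}. The use of a base with finitely many rational points follows Poonen \cite{Poonen}.

Conventions are collected in \S\ref{sect:notation}. Theorem~\ref{th:3} is proved in \S\ref{sect:converse}, using \S\ref{sect:mod} and \S\ref{sect:naive}. Theorems~\ref{th:1} and~\ref{th:2} are proved in \S\ref{sect:arith}.

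\section{Notation}
\label{sect:notation}
\emph{Throughout, the base field $k$ has characteristic zero, $l$ is a prime number, and $G=\Zz/l$.}

\subsection{Varieties}
A variety is a reduced quasi-projective $k$-scheme. We write $X\approx Y$ if $X\times\Aa^a\simeq Y\times\Aa^b$ for some $a,b$; this relation always ignores group actions. For a finite extension $k'/k$, we denote by $\Res_{k'/k}X$ the Weil restriction of $X_{k'}$.

An \emph{affine fibration} is a smooth affine morphism whose fibres, over all points, are affine spaces. Smoothness is automatic if source and target are smooth and equidimensional and all fibres have the same dimension. An \emph{affine bundle} is a composite of torsors under vector bundles; it is an affine fibration by the Quillen--Suslin theorem. If $Y\to X$ is an affine fibration with $X$ smooth and affine, then some $Y\times\Aa^a$ is a vector bundle over $X$, by a theorem of Asanuma \cite[Corollary~3.5]{Asa87}.

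\subsection{Group actions}
Representations of $G$ are viewed as $G$-varieties, and $V$ is \emph{moving} if $V^G=0$. A variety given without action carries the trivial one. We use freely that a $G$-morphism from a closed $G$-subvariety of an affine $G$-variety to a representation extends equivariantly.

\subsection{Framed varieties}
A $G$-morphism $g\colon Y\to X$ of smooth affine $G$-varieties is \emph{framed} if it has a \emph{presentation}. This means that there are representations $W,U$ and a $G$-morphism $\phi\colon X\times W\to U$, smooth along $\phi^{-1}(0)$, such that $Y\simeq\phi^{-1}(0)$ equivariantly over $X$. We call $X$ framed if $X\to\Spec k$ is so. Then $X^G$ is framed as well.

\begin{lemma}
The morphism $g$ is framed if and only if $[\Tan_Y]-[g^*\Tan_X]\in K_0^G(Y)$ comes from the representation ring of $G$.
\end{lemma}
\begin{proof}
The condition is clearly necessary. If it holds, embed $Y$ in $X\times W$. After enlarging $W$, the normal bundle is $\Oc_Y\otimes U$ for some representation $U$. Lifting this trivialisation, we obtain $\phi\colon X\times W\to U$ with zero scheme $Y\sqcup Y'$. Choose an invariant function $h$ equal to $1$ on $Y$ and to $0$ on $Y'$, and add a variable $z$ and the equation $hz=1$.
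\end{proof}

Thus \'etale morphisms, and morphisms between framed varieties, are framed. Every equidimensional smooth affine variety carries a vector bundle with framed total space. If $Y\to X$ is an affine fibration between framed varieties, the vector bundle given by Asanuma's theorem is stably trivial, so that $Y\approx X$.

\subsection{Motives and spectra}
\label{sect:motives}
We write $M(X)$ for the motive of a smooth variety \cite{MVW}, and $\red M(X)$ for the fibre of $M(X)\to\Zz$. An \emph{$l$-equivalence} is a morphism inducing an isomorphism of motives with coefficients in $\Zz/l$. By transfer, this may be checked after a field extension of degree prime to $l$. The variety $X$ is $l$-acyclic if and only if $l$ is invertible on $\red M(X)$.

We denote by $\mathcal{H}(k)$ and $\SH(k)$ the unstable and stable $\Aa^1$-homotopy categories \cite{MV,Voe}. We write $X_+\in\SH(k)$ for the suspension spectrum, $\fib(g)$ for the fibre of the map $Y_+\to X_+$ induced by $g\colon Y\to X$, and $\red X=\fib(X\to\Spec k)$. The shift is denoted by $P[1]$, and the \emph{twist} $(\Pp^1)^{\wedge c}\wedge P$ by $P\{c\}$. We say that $g$ is an \emph{equivalence} if $\fib(g)=0$, and that $X$ is \emph{acyclic} if $\red X=0$. These notions ignore group actions. If $k$ has finite $2$-cohomological dimension, a compact spectrum with zero motive is zero, by Bachmann's conservativity theorem \cite{Bachmann}.

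\subsection{Families of automorphisms}
A \emph{family} on an affine variety $X$ is an automorphism $\Phi$ of $X\times\Aa^m$ over $\Aa^m$, for some $m$, such that $\Phi(0)=\id$. Given $\rho\colon Y\to\Aa^m$ and $g\colon Y\to X$, we write $\Phi(\rho)g$ for the morphism $y\mapsto\Phi(\rho(y))(g(y))$. We call $X$ \emph{pliant} if any two morphisms $g,g'$ from a smooth affine variety to $X$ are related by $g'=\Phi(\rho)g$ for some $\Phi,\rho$. If $X$ is pliant, so is $X\times\Aa^a$.

Let $X,X'\subset\Aa^n$ be closed, let $\theta\colon X\to X'$ be an isomorphism, and let $\alpha,\beta$ be endomorphisms of $\Aa^n$ extending $\theta,\theta^{-1}$. As is well known, the automorphism
\begin{equation}
\label{eq:extend}
(x,y)\mapsto\big(y+\alpha(x),\;x-\beta(y+\alpha(x))\big)
\end{equation}
of $\Aa^{2n}$ restricts to $\theta$ on $X\times0$. The same formula applies with parameters.

\section{Modifications}
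\label{sect:mod}
\emph{In this section and the next, $k$ satisfies the assumptions of Theorem~\ref{th:3}.}

\subsection{Replacing a subvariety}
Let $A$ be a framed $G$-variety, $X\subset A$ a smooth closed $G$-subvariety, and $g\colon Y\to X$ a framed $G$-morphism. Choose a $G$-morphism $s\colon A\to V$ to a representation, with zero scheme $X$. Choose a presentation $\phi$ of $g$, and extend it to $A\times W$. We set
\[
A[Y/X]=\{(a,w,u)\in A\times W\times\Hom(V,U)\;:\;u\,s(a)=\phi(a,w)\}.
\]

\begin{lemma}
\label{lemm:mod}
The $G$-variety $E=A[Y/X]$ is framed, and has the following properties.
\begin{enumerate}[(i)]
\item The morphism $E\to A$ is an affine bundle over $A-X$. It is transversal to $X$, and the preimage of $X$ is $Y\times\Hom(V,U)$. It is smooth if $g$ is so.
\item $E^G$ is the product of $A^G[Y^G/X^G]$ with an affine space. If $X^G=A^G$, it is the product of $Y^G$ with an affine space.
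\item If $g$ is an $l$-equivalence, so is $E\to A$. If $X$ is framed of codimension $c$, then $\fib(E\to A)\simeq\fib(g)\{c\}$.
\item If $Y\neq\varnothing$, then $E$ is independent of the choices up to $\approx$.
\end{enumerate}
\end{lemma}
\begin{proof}
Where $s\neq0$, the defining equation is affine-linear and submersive in $u$. Where $s=0$, it is submersive in the directions tangent to $X\times W$. This shows that $E$ is framed, and gives (i). Statement (ii) is read off from the equation. Statement (iii) follows from (i) and homotopy purity \cite[\S3, Theorem~2.23]{MV}; when $X$ is framed, its normal bundle is stably trivial.

For (iv) we forget the actions. Adding redundant generators to $s$ multiplies $E$ by an affine space. So does adding to $\phi$ new variables $w'$ and equations $w'=h(a,w)$. It therefore suffices to compare $E_1,E_2$ defined by the same $s$, the same embedding $Y\subset X\times W$, and two systems of equations $\phi_1,\phi_2$ with values in the same $U$. Write $\phi_2=\mu\phi_1+\nu s$, with matrices $\mu,\nu$ of functions on $A\times W$. The matrix $\mu$ is invertible along $Y$. Consider
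\[
E_1\times\Hom(\Lambda^2V,U)\to E_2,\qquad(a,w,u,\beta)\mapsto(a,w,\mu u+\nu+\beta(s\wedge-)).
\]
Where $s\neq0$, every linear map $V\to U$ vanishing on $s$ has the form $\beta(s\wedge-)$. Where $s=0$, the matrix $\mu$ is invertible. In both cases the fibre is an affine space of dimension $\dim\Hom(\Lambda^2V,U)$. Hence this morphism is an affine fibration.
\end{proof}

\subsection{Suspensions}
Let $X=\phi^{-1}(0)\subset W$ be a framed $G$-variety, and $V\neq0$ a representation. We set
\[
\Sigma^VX=V[X/0]=\{(v,w,u)\in V\times W\times\Hom(V,U)\;:\;uv=\phi(w)\},
\]
and write $\Sigma^cX$ when $V=\Aa^c$. This variety has rational points, and $\red{\Sigma^cX}\simeq\red X\{c\}$. If $X\approx Y$ are non-empty, then $\Sigma^cX\approx\Sigma^cY$. If $V$ is moving, then $(\Sigma^VX)^G=X^G\times\Hom_G(V,U)$.

\begin{proposition}
\label{prop:susp}
Let $X,Y$ be framed varieties with rational points.
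\begin{enumerate}[(i)]
\item Let $f\colon\red Y\to\red X$ be a morphism in $\SH(k)$. For $c\gg0$, the morphism $f\{c\}$ is induced by a morphism of varieties $\Sigma^cY\to\Sigma^cX$.
\item If $X$ is acyclic, then $\Sigma^cX$ is pliant for $c\gg0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $x\in X(k)$. In $\Sigma=\Sigma^cX$, consider the open subvariety $O=\{v\neq0\}$ and the closed subvariety $L=\{(v,x,0)\}\simeq\Aa^c$. The inclusion $L\cap O\to O$ is a section of an affine bundle. By purity, we have in the pointed homotopy category
\[
\Sigma\simeq\Sigma/L\simeq(\Sigma/O)\big/\big(L/(L\cap O)\big)\simeq(\Pp^1)^{\wedge c}\wedge(X,x).
\]
The group $\Hom(\red Y,\red X)$ is the colimit over $c$ of the sets of pointed homotopy classes of maps $(\Pp^1)^{\wedge c}\wedge Y\to(\Pp^1)^{\wedge c}\wedge X$, by \cite[Theorem~5.2]{Voe}. So for $c\gg0$, the morphism $f\{c\}$ comes from $\mathcal{H}(k)$, and in (ii) the variety $\Sigma$ is contractible in $\mathcal{H}(k)$. We conclude using Proposition~\ref{prop:naive} below.
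\end{proof}

In particular, two suspensions by moving representations make any acyclic framed $G$-variety pliant, and only multiply its fixed locus by an affine space.

\begin{lemma}
\label{lemm:pullback}
Let $\pi\colon W'\to W$ be a $G$-morphism between representations, $Z\subset W$ a framed closed $G$-subvariety, and $S$ a framed variety. Let $X=W[(Z\times S)/Z]$ and $Y=X\times_WW'$. Then $Y$ is framed, and $\red Y\to\red X$ is the smash product of $\red S$ with the map $W'/(W'-\pi^{-1}Z)\to W/(W-Z)$.
\end{lemma}
\begin{proof}
The morphism $X\to W$ is smooth and framed, hence so is $Y\to W'$. In $\SH(W)$, the fibre of $X_+\to W_+$ vanishes on $W-Z$, and restricts to the constant spectrum $\red S$ on $Z$. By localisation, it is $\red S\wedge W/(W-Z)$. This identification pulls back to $W'$, and the statement follows.
\end{proof}

\subsection{Extending a morphism of fixed loci}
\begin{lemma}
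\label{lemm:extension}
Let $X,A$ be framed $G$-varieties, and $f\colon X^G\to A^G$ a morphism. There are a moving representation $V$, a trivial representation $H$, and a $G$-morphism $j\colon X\times H\to\Sigma^VA$, such that $(\Sigma^VA)^G=A^G\times H$ and $j^G=f\times\id_H$. If $f$ is an isomorphism, then $j$ lifts to a closed $G$-embedding into $\Sigma^VA\times V'$, for some moving $V'$.
\end{lemma}
\begin{proof}
Let $N\subset\Oc(X)$ be the sum of the non-trivial eigenspaces. It generates the ideal of $X^G$, which therefore equals $N+N^2$. Choose $v\colon X\to V$ with zero scheme $X^G$ and $V$ moving. Let $\phi\colon W\to U$ be a presentation of $A$, and let $H=\Hom_G(V,U)$. All the following choices are made equivariantly.

Extend $f$ to $w\colon X\to W$, and write $\phi(w)=uv$ with $u\colon X\to\Hom(V,U)$. Choose $\rho\colon X\to\Hom(U,W)$ which is a right inverse of $d\phi_w$ along $X^G$. Write $\phi(w+z)=\phi(w)+D(w,z)z$, with $D(w,0)=d\phi_w$. Then
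\[
(x,h)\mapsto\big(v,\;w+\rho hv,\;u+D(w,\rho hv)\rho h\big)
\]
maps $X\times H$ to $\Sigma^VA$, and induces $(x,h)\mapsto(f(x),u(x)+h)$ on fixed loci. We obtain $j$ by subtracting from $h$ the invariant component of $u(x)$.

If $f$ is an isomorphism, the algebra $\Oc(X\times H)$ is generated by $N$ and the image of $j^*$. Finitely many eigenfunctions in $N$ suffice, and they define the morphism to $V'$.
\end{proof}

\section{A converse to Smith's theory}
\label{sect:converse}
\subsection{The statement}
\label{sect:statement}
Let $K/k$ be a finite field extension. Let $T=(\Res_{K/k}\Gm)/\Gm$ and $b\in T(k)$. Consider the finite varieties
\[
Z_*=\{x\in T: x^l=1,\ x\neq1\},\qquad Z_b=\{x\in T:x^l=b\}.
\]

\begin{theorem}
\label{th:converse}
Let $F$ be an $l$-acyclic smooth affine variety which receives a morphism from $Z_*\sqcup Z_b$. There is an action of $G$ on an affine space whose fixed locus $S$ is stably birational to $F$, and admits a morphism $S\to F$ having a section.
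\end{theorem}

Theorem~\ref{th:3} is the case $K=k$.

\begin{remark}
Let $F$ be a smooth complex affine surface whose singular cohomology modulo $l$ is that of a point. It is rational \cite{GP}. The boundary of a normal crossing compactification is a tree of rational curves, which form a basis of the Picard group modulo $l$. By localisation and duality, $F$ is $l$-acyclic. So for complex surfaces, the condition given by Smith's theory characterises the retracts of fixed loci.
\end{remark}

We call a variety $S$ \emph{realisable}, resp.\ \emph{weakly realisable}, if $S\approx A^G$ for a framed $G$-variety $A$ such that $A\approx\Spec k$, resp.\ such that $A$ is acyclic. If $S$ is realisable, we see by multiplying $A$ by a representation that some $S\times\Aa^a$ is the fixed locus of an action on an affine space.

Let $F$ be a framed $G$-variety, $Z\subset W$ a framed closed $G$-subvariety of a representation, and $Z\to F$ a $G$-morphism. Using its graph, we set
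\[
F\langle Z\subset W\rangle=(F\times W)[Z/(F\times Z)].
\]
If $Z\neq W$, this variety is stably birational to $F$, and its projection to $F$ has a section. The graph is a section of $F\times Z\to Z$, so Lemma~\ref{lemm:mod} gives a triangle
\begin{equation}
\label{eq:triangle}
\red{F\langle Z\subset W\rangle}\to\red F\to\red F\wedge Z_+\{c\}.
\end{equation}

We will also need the variety
\[
Q_b=\{(x_1,\dots,x_l)\in T^l:x_1\cdots x_l=b\},
\]
on which $G$ acts by cyclic permutations. Its tangent bundle is $\Oc\otimes\mathfrak{q}$, where the Lie algebra $\mathfrak{q}$ of $Q_1$ is a moving representation. Hence $Q_b$ is framed. The varieties $Q_b$ and $Q_1$ are both isomorphic to $T^{l-1}$, whereas
\[
Q_b^G=Z_b\quad\text{and}\quad Q_1^G=\Spec k\sqcup Z_*.
\]

\begin{lemma}
\label{lemm:isogeny}
The finite \'etale $G$-morphism $Q_b\to Q_1$ given by $(x_i)\mapsto(x_i^l/b)$ induces an isomorphism of motives with coefficients in $\Zz[1/l]$.
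\end{lemma}
\begin{proof}
It suffices to treat the $l$-th power map $\pi$ of $T$, and we allow $K$ to be any \'etale algebra. The map $\pi$ extends to a finite endomorphism of $\Pp(K)$, which acts on $M(\Pp(K))$ by powers of $l$. It respects the stratification of $\Pp(K)-T$ by the tori attached to \'etale algebras of smaller degree over finite extensions of $k$. By induction and localisation, $\pi_*$ is invertible on the motive with compact supports $M^c(T)[1/l]$. So is $\pi^*$, because $\pi_*\pi^*=l^{\dim T}$. Finally $M(\pi)$ is dual to $\pi^*$.
\end{proof}

\subsection{Actions on acyclic varieties}
\begin{lemma}
\label{lemm:weak}
Let $g\colon Y\to X$ be a $G$-morphism of framed $G$-varieties, which is an equivalence.
\begin{enumerate}[(i)]
\item If $X^G$ is weakly realisable, so is $Y^G$.
\item Some twist of $\fib(g^G)$ is isomorphic to $\red S$, with $S$ framed and weakly realisable.
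\end{enumerate}
\end{lemma}
\begin{proof}
If $X$ is closed in an acyclic framed $G$-variety $A$, then $A[Y/X]$ is acyclic, and Lemma~\ref{lemm:mod} describes its fixed locus. For (ii), take for $A$ a representation. For (i), Lemma~\ref{lemm:extension} allows us to achieve $A^G=X^G$, after multiplying $X$ and $Y$ by a trivial representation.
\end{proof}

Let $\Rc\subset\SH(k)$ be the class of objects isomorphic to $\red S\{n\}$, with $n\in\Zz$ and $S$ framed and $l$-acyclic. Define $\Dc\subset\Rc$ by requiring in addition that $S$ be weakly realisable. Both conditions on $S$ are preserved by $\Sigma^c$. By Lemma~\ref{lemm:pullback}, we have $P\wedge Z_+\in\Rc$ whenever $P\in\Rc$ and $Z$ is framed.

\begin{lemma}
\label{lemm:RD}
Let $P\in\Rc$.
\begin{enumerate}[(i)]
\item Each of $\Rc$ and $\Dc$ is closed under fibres of morphisms between its objects.
\item If $S$ is framed and $\red S\in\Dc$, then $S$ is weakly realisable.
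\item $P\oplus P\{1\}[-1]\in\Dc$.
\item Some morphism $P\wedge(Z_b)_+\to P\oplus\big(P\wedge(Z_*)_+\big)$ has its fibre in $\Dc$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): By Proposition~\ref{prop:susp}, a twist of the given morphism is induced by a morphism $S'\to S$ of framed $l$-acyclic varieties. For $\Rc$, embed $S$ in $\Aa^n$ and consider $\Aa^n[S'/S]$. For $\Dc$, we may assume that $S',S$ are the fixed loci of acyclic framed $G$-varieties. The morphism $j$ of Lemma~\ref{lemm:extension} is then an equivalence, and we apply Lemma~\ref{lemm:weak}(ii).

(ii): Let $S$ be any framed $l$-acyclic variety. Let $V$ be a sum of $c$ non-trivial characters, and let $Y$ be the pullback of $\Sigma^cS$ along the invariant morphism $V\to\Aa^c$, $(v_i)\mapsto(v_i^l)$. The map $V/(V-0)\to\Aa^c/(\Aa^c-0)$ is multiplication by $l^c$ on motives. By Lemma~\ref{lemm:pullback} and conservativity, $Y\to\Sigma^cS$ is an equivalence. Since $Y^G\approx S$, Lemma~\ref{lemm:weak}(i) shows that $S$ is weakly realisable as soon as $\Sigma^cS$ is.

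If now $\red S\in\Dc$, Proposition~\ref{prop:susp} gives an equivalence from some $\Sigma^c\Sigma^aS$ to a weakly realisable framed variety. We apply Lemma~\ref{lemm:weak}(i) with trivial actions, and then the previous observation twice.

(iii): We may assume that $P=\red S$. Take $c=1$ above. The morphism $Y^G\to\Sigma^1S$ is zero on reduced spectra, because the homotopy $(t,x)\mapsto(t,x,0)$ moves $S$ into the affine space $\{v=1\}$. We apply Lemma~\ref{lemm:weak}(ii).

(iv): Again let $P=\red S$. Embed $Q_1$ in a representation $W$, and extend a presentation of $Q_b\to Q_1$ to $\psi\colon W\times W_1\to U$. The morphism
\[
\pi\colon W\times W_1\to W\times U,\qquad(w,w_1)\mapsto(w,\psi(w,w_1)),
\]
is transversal to $Z=Q_1\times0$, and $\pi^{-1}Z=Q_b$. The same holds on fixed loci. Form $Y\to X$ as in Lemma~\ref{lemm:pullback}. Then $\red Y\to\red X$ is a twist of $P\wedge(Q_b)_+\to P\wedge(Q_1)_+$, which is invertible by Lemma~\ref{lemm:isogeny} and conservativity. On fixed loci we obtain a twist of $P\wedge(Q_b^G)_+\to P\wedge(Q_1^G)_+$. We apply Lemma~\ref{lemm:weak}(ii).
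\end{proof}

\begin{proposition}
\label{prop:weak}
Let $F$ be as in Theorem~\ref{th:converse}, and framed. Embed
\[
Z=(Z_b\times\Aa^1)\sqcup\big(Z_*\times(\Aa^1-\{0,1\})\big)
\]
as a proper closed subvariety of an affine space $W$, and map it to $F$ through $Z_b\sqcup Z_*$. Then $F\langle Z\subset W\rangle$ is weakly realisable.
\end{proposition}
\begin{proof}
By Lemma~\ref{lemm:RD}(i), the classes $\Rc,\Dc$ are stable under $[-1]$, and $\overline\Rc=\bigcup_n\Rc[n]$ and $\overline\Dc=\bigcup_n\Dc[n]$ are triangulated subcategories of $\SH(k)$. By (iii), every object of $\overline\Rc$ is a summand of one of $\overline\Dc$. By Thomason's theorem \cite[Theorem~2.1]{Thomason}, an object of $\overline\Rc$ then lies in $\overline\Dc$ if and only if its class vanishes in the cokernel of $K_0(\overline\Dc)\to K_0(\overline\Rc)$.

In this cokernel, twisting is the identity by (iii). With $P=\red F$, we deduce from (iv) that
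\[
[P\wedge Z_+]=[P\wedge(Z_b)_+]-[P\wedge(Z_*)_+]=[P].
\]
In view of \eqref{eq:triangle}, the reduced spectrum of $F\langle Z\subset W\rangle$ lies in $\overline\Dc\cap\Rc$.

Now let $P'\in\Rc$ be such that $P'[-1]\in\Dc$. It is the fibre of the projection $P'\oplus P'\{1\}[-1]\to P'\{1\}[-1]$, hence lies in $\Dc$. By induction $\overline\Dc\cap\Rc=\Dc$, and we conclude by (ii).
\end{proof}

\subsection{Actions on the affine space}
\begin{proposition}
\label{prop:exchange}
Let $X,Y$ be acyclic framed $G$-varieties such that $X\approx Y$. If $X^G$ is realisable and has a rational point, then $Y^G$ is realisable.
\end{proposition}
\begin{proof}
Suspending both varieties, we may assume that $X$ is pliant. By Lemma~\ref{lemm:extension}, after multiplying $X$ by a trivial representation, we may embed it in a framed $G$-variety $A\approx\Spec k$ with $A^G=X^G$. Multiplying $A$ by a moving representation, we may assume that $A\simeq\Aa^n$ as a variety. Multiplying $Y$ by a representation, we may assume that $Y\simeq X\times\Aa^d$ as a variety. Let $i\colon Y\to X$ be the projection, which need not be equivariant.

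Let $g\colon Y\to X$ be the constant morphism at a rational fixed point. Then $g=\Phi(\rho)i$ for a family $\Phi$ on $X$ and some $\rho\colon Y\to\Aa^m$. Multiply $A$ by a moving representation of dimension $n$. By \eqref{eq:extend}, we may now extend $\Phi$ to an automorphism of $A\times\Aa^m$ over $\Aa^m$.

Form $E=A[Y/X]$ using $g$. As $E^G\approx Y^G$, it suffices to prove that $E\approx\Spec k$. Extend $\rho$ to $A\times W$, and let
\[
E'=\{(a,w,z,u,u')\;:\;u\,s(a)=\phi(a,w),\quad u's(a)=z-\rho(a,w)\},
\]
where $z\in\Aa^m$ and $u'\in\Hom(V,\Aa^m)$. Eliminating $z$, we see that $E'\approx E$. We claim that
\[
E'\to A,\qquad(a,w,z,u,u')\mapsto\Phi(z)^{-1}(a),
\]
is an affine fibration. Let $c=\dim V$ and $r=\dim U$, so that $d=\dim W-r$. Over a point outside $X$, the coordinates $z,w$ are free and $s(a)\neq0$. The fibre is thus a torsor under a vector bundle of rank $(r+m)(c-1)$ on $\Aa^m\times W$. Over a point $x\in X$, we have $s(a)=0$, so that $y=(a,w)$ lies in $Y$ and $z=\rho(y)$. The remaining condition reads $i(y)=x$, and $u,u'$ are free. In both cases the fibre is an affine space of dimension $d+(r+m)c$. This proves the claim, whence $E\approx A\approx\Spec k$.
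\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:converse}]
Replacing $F$ by a vector bundle over it, we may assume it framed. By Proposition~\ref{prop:weak}, we may then assume that $F=A^G$, where $A$ is an acyclic framed $G$-variety. After suspending, we may also assume that $A$ is pliant and has a rational point $a_0$, not necessarily fixed. Let $A_0$ be the variety $A$ with the trivial action.

For $Z\subset W$ framed, form $A_0\langle Z\subset W\rangle$ using the constant morphism $a_0$. It is acyclic by \eqref{eq:triangle}, and has a rational fixed point above $(a_0,0)$. Its fixed locus is $\approx A_0\langle Z^G\subset W^G\rangle$. Call $Z\subset W$ \emph{good} if the variety underlying $A_0\langle Z\subset W\rangle$ is realisable. Comparing the given action with the trivial one, in both directions, Proposition~\ref{prop:exchange} shows that
\begin{equation}
\label{eq:good}
Z\subset W\text{ is good}\iff Z^G\subset W^G\text{ is good}.
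\end{equation}
(We only use this when $Z^G\neq\varnothing$.) Letting $G$ act on additional coordinates only, we see that goodness is unchanged when $W$ is replaced by $W\times\Aa^n$. By \eqref{eq:extend}, it therefore depends only on the variety $Z$.

The point is good, as one sees with $W=0$. Let $Z'$ be the disjoint union of $l-1$ copies of $Z_*$. Applying \eqref{eq:good} three times, we find in succession that the following varieties are good:
\[
\Spec k\sqcup(G\times Z_*)\simeq Q_1^G\sqcup Z',\qquad
Q_1\sqcup(Z'\times\mathfrak{q})\simeq Q_b\sqcup(Z'\times\mathfrak{q}),\qquad
Z_b\sqcup Z'.
\]

Let $Z=Z_b\sqcup Z'$, embedded in $\Aa^1$. By assumption there is a morphism $f\colon Z\to A^G$, which we use to form $A\langle Z\subset\Aa^1\rangle$. Since $A$ is pliant, $f=\Phi(\rho)a_0$ for some $\Phi,\rho$. Extending $\rho$ to $\Aa^1$, we obtain an automorphism of $A\times\Aa^1$ over $\Aa^1$ which carries $a_0\times Z$ to the graph of $f$. By Lemma~\ref{lemm:mod}(iv), we have $A\langle Z\subset\Aa^1\rangle\approx A_0\langle Z\subset\Aa^1\rangle$. The latter variety has trivial action, and is realisable. By Proposition~\ref{prop:exchange}, the variety $F\langle Z\subset\Aa^1\rangle$ is realisable, and the theorem follows.
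\end{proof}

\section{Actions over number fields}
\label{sect:arith}
\subsection{Fake projective planes}
A fake projective plane is a smooth projective complex surface $B\not\simeq\Pp^2$ with the Betti numbers of $\Pp^2$. We use the following results.
\begin{itemize}
\item There are such surfaces with $H_1(B,\Zz)\simeq(\Zz/2)^3$, and with $H_1(B,\Zz)\simeq\Zz/7$. This is due to Cartwright and Steger \cite{CS}; see the table in \cite[Appendix]{GKMS}.
\item The surface $B$ is a compact arithmetic quotient of the ball (see \cite{PY}). It is defined over a number field, and has finitely many points in every number field. This is Ullmo's theorem on projective Shimura varieties of abelian type \cite[Th\'eor\`eme~3.2]{Ullmo}, combined with the Chevalley--Weil theorem to pass between commensurable lattices.
\item $\CH_0(B)=\Zz$. This is a case of Bloch's conjecture: the Albanese map on zero-cycles of degree zero is bijective for smooth projective complex surfaces with $p_g=0$ \cite{OAI-Bloch}.
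\end{itemize}

\begin{proposition}
\label{prop:fake}
Over some number field $k_0$, there is an $l$-acyclic framed variety $F_0$ with a rational point and a smooth morphism to a fake projective plane $B$.
\end{proposition}
\begin{proof}
Choose $B$ such that the order of $H_1(B,\Zz)$ is prime to $l$, and use coefficients in $\Lambda=\Zz_{(l)}$. The cohomology ring of $B$ is $\Lambda[h]/h^3$, where $h$ is a divisor class of self-intersection $1$. The idempotent correspondence
\[
\epsilon=\Delta_B-1\times h^2-h\times h-h^2\times1
\]
acts by zero on $\CH_*(B)\otimes\Qq$. By the argument of Bloch--Srinivas \cite{BS}, it is nilpotent modulo torsion, hence torsion. The $l$-primary torsion of $\CH^2(B\times B)$ embeds in $H^3(B\times B,\Qq_l/\Zz_l)$ by \cite{CTSS}, and this group vanishes. So $\epsilon$ is killed by an integer prime to $l$. By specialisation, this holds over a number field $k_0$, and we may assume that $h^2$ is the class of a point $p\in B(k_0)$. Thus $(1,h,h^2)$ identifies $M(B)$ with $\Lambda\oplus\Lambda(1)[2]\oplus\Lambda(2)[4]$, and $(1,h)$ identifies $M(B-p)$ with $\Lambda\oplus\Lambda(1)[2]$.

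By Jouanolou's trick, there is a framed variety $A$ which is an affine bundle over the $\Gm$-torsor on $B$ of class $h$. Let $X\subset A$ be the fibre over $p$. The motive $M(A-X)$ is the fibre of $h\colon M(B-p)\to M(B-p)(1)[2]$, so that $\red M(A-X)\simeq\Lambda(2)[3]$. Choose $x\in X(k_0)$, and let $F_0=A[x/X]$. It is smooth over $B$, and has a rational point. We have a Gysin triangle
\[
\Lambda(2)[3]\xrightarrow{\partial}\red M(A-X)\to\red M(F_0).
\]
The morphism $\partial$ is an element of $\Lambda$, which may be computed in singular homology. There it becomes the boundary map $H_0(X)\to H_3(A-X)$. This map is surjective, because $A$ has the homology of the $5$-sphere with coefficients in $\Lambda$. Hence $\partial$ is invertible.
\end{proof}

\subsection{Separating strata}
A \emph{stratification} of a variety is a partition into non-empty smooth subvarieties $C_i=Z_{i-1}-Z_i$, where $Z_0\supset\dots\supset Z_q=\varnothing$ are closed.

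\begin{lemma}
\label{lemm:separate}
Let $k'\supset k\supset k_0$ be number fields, and $(C_i)$ a stratification of $\Aa^n$ over $k$. There are an $l$-acyclic framed $k$-variety $F_1$ and pairwise disjoint smooth closed subvarieties $R_i\subset F_1$ such that:
\begin{enumerate}[(i)]
\item $F_1(k')=\bigcup_iR_i(k')$;
\item $R_i$ is an affine bundle over $C_i\times N_i$, where $N_i$ is smooth and $N_i(k)\neq\varnothing$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $0<j<q$, choose $s_j\colon\Aa^n\to\Aa^c$ with zero set $Z_j$, where $c\geq1$ is independent of $j$. Let $D=F_0^c$, and let $N\subset D$ be the union of the fibres of $D\to B^c$ over the finitely many points underlying $B^c(k')$. It is smooth of codimension $2c$, and contains $D(k')$. Choose $x\in N(k)$, and a morphism $y\colon D\to\Aa^c$ vanishing on $N$ and smooth at $x$. Let $\phi\colon D\times W\to U$ be a presentation of $x\to D$, and let
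\[
D'=(D\times\Aa^c)[x/(D\times0)]=\{(z,v,w,u):uv=\phi(z,w)\}.
\]
Write $y=\mu\phi$, and let $\delta=\det(\mu u)$. Since $y=\mu uv$ on $D'$, the function $\delta$ vanishes wherever $z\in N$ and $v\neq0$. On the fibre $D'_0=\Hom(\Aa^c,U)$ over $v=0$, the matrix $\mu$ is constant and surjective. So there is $x'\in D'_0(k)$ with $\delta(x')\neq0$.

Let $D''=D'[x'/D'_0]$. It is smooth over $\Aa^c$, and its fibre over $0$ is an affine space on which $\delta$ is a non-zero constant. The complement of this fibre is an affine bundle over $D\times(\Aa^c-0)$. The preimage $N''$ of $N\times(\Aa^c-0)$ is \emph{closed} in $D''$, because it is the set where $z\in N$ and $\delta=0$.

Let $F_1$ be the fibre product over $\Aa^n$ of the varieties $s_j^*D''$. It is framed and smooth over $\Aa^n$, and its restriction to $C_i$ is an affine bundle over $C_i\times D^{q-i}$. As $D$ is $l$-acyclic, the Gysin triangles show that $F_1\to\Aa^n$ is an $l$-equivalence. Let $R_i$ be the preimage of $C_i\times N^{q-i}$. It is the set where $s_j=0$ for $j<i$ and the $j$-th component lies in $N''$ for $j\geq i$. Hence it is closed, and (i) and (ii) are clear.
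\end{proof}

\subsection{A stratification of the affine space}
Let $k$ be a number field. Choose cyclic extensions $K/k$ of degree $l+1$ and $L/k$ of degree $l(l+1)+1$. The degree $e$ of $KL/k$ is the product of these two numbers, and is prime to $l$.

\begin{definition}
A smooth variety $C$ is \emph{induced} if it admits a morphism to the spectrum of a finite field extension of $k$ other than $k$. It is \emph{toral} if there are a non-trivial torus $T$ split by $KL$, an action of $T$ on $C$, and a morphism $\chi\colon C\to T$ such that $\chi(tx)=t^e\chi(x)$.
\end{definition}

\begin{lemma}
\label{lemm:strata}
Let $Z$ be a finite variety without rational point. Some affine space has a stratification whose strata are induced or toral, such that for every $z\in Z$ some induced stratum has a point in the residue field of $z$.
\end{lemma}
\begin{proof}
First let a torus split by $KL$ act on a variety $X$ with empty fixed locus. We claim that $X$ has a stratification with induced or toral strata. By noetherian induction, it suffices to find one non-empty invariant open subvariety of either kind, and we may assume $X$ smooth and irreducible. If $X$ is not geometrically irreducible, it is induced. Otherwise, the quotient $T$ of the torus which acts faithfully is non-trivial, and acts generically freely. The generic fibre of the rational quotient is a $T$-torsor, whose class is killed by $e$. This gives a rational map $\chi$ as in the definition, whose domain is toral. The claim is proved.

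Let now $\Aa^n$ be the space of endomorphisms of trace $1$ of a vector space of dimension $l(l+1)+1$. Let $X\subset\Aa^n$ be the closed subvariety of idempotents. Identifying the vector space with $L$, we let $\Res_{L/k}\Gm$ act on $X$ by conjugation. The fixed locus is $\Spec L$, which is induced, and the claim applies to its complement.

Next identify the vector space with the algebra $k\times K^l$, whose torus of units acts on $\Aa^n-X$ by conjugation. By the claim, it remains to stratify the fixed locus. It is an open subvariety of $(\Res_{K/k}\Aa^1)^l$, which over $K$ is the complement in $\Aa^{l(l+1)}$ of the origin and the basis vectors. Stratify it according to the Galois orbit of the set $I$ of non-zero coordinates. If $I$ is not Galois-stable, the stratum is induced. Otherwise $|I|\geq l+1$, so that the stratum is a whole torus, and is toral.

We obtain a stratification $(C_i)$ of $\Aa^n$. Finally, embed $Z$ in $\Aa^1$, and stratify $\Aa^{n+1}$ by the $C_i\times(\Aa^1-Z)$ and the $\Aa^n\times z$ for $z\in Z$.
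\end{proof}

Let $T$ be a torus split by $KL$, and $\mathfrak{p}$ a prime of $k$ completely split in $KL$. Then $T$ is split over $k_\mathfrak{p}$, and the valuation gives a surjection
\begin{equation}
\label{eq:val}
T(k)\to\Zz^{\dim T}.
\end{equation}
Indeed the norm $\Res_{KL/k}T\to T$ is surjective on $k_\mathfrak{p}$-points, and its source satisfies weak approximation.

\begin{lemma}
\label{lemm:cover}
Let $m$ be a prime number not dividing $le$. Assume that $k$ contains the $m$-th roots of unity, and let $k'/k$ be cyclic of degree $m$. If $C$ is toral, then $X=\Res_{k'/k}C$ has a finite \'etale cover $Y\to X$ which is an $l$-equivalence, with $Y(k)=\varnothing$.
\end{lemma}
\begin{proof}
By Chebotarev's theorem, we may choose $\mathfrak{p}$ as above inert in $k'$. Norms from $T(k')$ have valuation divisible by $m$, so by \eqref{eq:val} some $\gamma\in T(k)$ is not a norm. Let $\nu\colon X\to\Res_{k'/k}T\to T$ be the composite of $\chi$ and the norm. Set
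\[
Y=\{(x,t)\in X\times T:\nu(x)=\gamma t^m\}.
\]
For a rational point $(x,t)$, both $\nu(x)$ and $t^m$ would be norms. Hence $Y(k)=\varnothing$.

To compare the motives we may extend scalars to $KLk'$, whose degree is prime to $l$. Then $T$ is split, and acts on $X=C^m$ through the first factor, with $\nu(\tau x)=\tau^e\nu(x)$. It acts on $Y$ by $\tau\cdot(x,t)=(\tau^mx,\tau^et)$. As $e$ is prime to $m$, the subgroup $T[m]$ acts as the full group of deck transformations. The morphisms $\Zz\to M(\Gm)$ defined by $1$ and by an $m$-th root of unity differ by an $m$-torsion element of $\Hom(\Zz,\Zz(1)[1])=k^\times$. Therefore $T[m]$ acts trivially on $M(Y)[1/m]$. Since $M(X)[1/m]$ is the summand of invariants, the statement follows.
\end{proof}

\subsection{Rational fixed points}
\begin{proof}[Proof of Theorem~\ref{th:1}]
By Weil restriction, an example over a finite extension of $k$ gives one over $k$. Choose a prime number $m$ not dividing $l(l+1)(l(l+1)+1)$. We may thus assume that $k$ contains $k_0$ and the roots of unity of order $4lm$. Then $k$ is totally imaginary, so \S\ref{sect:converse} applies. Choose $K$ and $L$ as above.

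Let $T=(\Res_{K/k}\Gm)/\Gm$. By Kummer theory, $T(k)=K^\times/k^\times$ has no $l$-torsion. By \eqref{eq:val}, it contains an element $b$ which is not an $l$-th power. So the variety $Z=Z_*\sqcup Z_b$ of \S\ref{sect:statement} has no rational point. Let $(C_i)$ be the stratification given by Lemma~\ref{lemm:strata}. There are infinitely many cyclic extensions $k'/k$ of the prime degree $m$, so we may choose one over which no induced stratum has a point. Let $F_1$ and $R_i$ be given by Lemma~\ref{lemm:separate}.

The variety $F_2=\Res_{k'/k}F_1$ is framed. It is $l$-acyclic, because it becomes $F_1^m$ over $k'$. It has a rational point, and all its rational points lie in the disjoint smooth closed subvarieties $X_i=\Res_{k'/k}R_i$. Let $X$ be the union of those $X_i$ for which $C_i$ is not induced. The other $X_i$ have no rational point, and their union receives a morphism from $Z$. Hence $F_2(k)=X(k)$, and there is a morphism $Z\to F_2-X$.

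If $C_i$ is toral, so is $C_i\times N_i$, and $X_i$ is an affine bundle over $\Res_{k'/k}(C_i\times N_i)$. Pulling back the covers of Lemma~\ref{lemm:cover}, we obtain a finite \'etale $l$-equivalence $Y\to X$ with $Y(k)=\varnothing$. Let
\[
F=F_2[Y/X].
\]
By Lemma~\ref{lemm:mod}, it is $l$-acyclic, it has no rational point, and it receives a morphism from $Z$. The variety $F_2$ is smooth and connected, and has a rational point. Its $\kt$-points are therefore dense, and those outside $X$ lift to $F$.

Theorem~\ref{th:converse} gives an action on an affine space whose fixed locus $S$ admits morphisms $S\to F$ and $F\to S$. Thus $S(k)=\varnothing$ and $S(\kt)\neq\varnothing$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
Let $\sigma$ generate the action of Theorem~\ref{th:1}, and let $\gamma\in\kt^n$ be a fixed point. The differential $d\sigma_\gamma$ has finite order, so it preserves a lattice $\mu\cdot k[[t]]^n$. We may take $\mu\in\mathrm{GL}_n(k[t,t^{-1}])$. By Taylor's formula, for $N\gg0$ the polynomial map
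\[
y\mapsto t^{-N}\mu^{-1}\big(\sigma(\gamma+t^N\mu y)-\gamma\big)
\]
has coefficients in $k[[t]]$, and is linear modulo $t$. In this formula, replace $\gamma$ by an element of $k[t,t^{-1}]^n$ congruent to it modulo $t^{N+1}\mu\cdot k[[t]]^n$. This conjugates the map by a translation which is trivial modulo $t$. The resulting map $\sigma_t$ has coefficients in $k[[t]]\cap k[t,t^{-1}]=k[t]$, and $\sigma_t^l=\id$. The map $\sigma_0$ is linear; let $P$ be its fixed subspace. For $\lambda\in k^\times$, the map $\sigma_\lambda$ is conjugate to $\sigma$, hence fixes no rational point.

Substituting the equations of $Y$ repeatedly in a fixed anisotropic binary quadratic form, we obtain one polynomial $f$ whose set of rational zeroes is $Y(k)$. The automorphism $(x,y)\mapsto(x,\sigma_{f(x)}(y))$ has the required property.
\end{proof}

\section{Morphisms to a suspension}
\label{sect:naive}
Let $X$ be a framed variety with a presentation $\phi\colon W\to\Aa^r$, and let $c\geq r+3$. We write
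\[
\Sigma=\Sigma^cX=\{(v,w,u):v_1u_1+\dots+v_cu_c=\phi(w)\},\qquad v_j\in\Aa^1,\quad u_j\in\Aa^r.
\]
For a $k$-algebra $R$, let $E(R)$ be the set of automorphisms $\Phi(\rho)$ of $\Sigma_R$, where $\Phi$ is a family on $\Sigma$ and $\rho\in R^m$. It is a group, since inverses of families, and products of families in separate parameters, are families. A point of $\Sigma(R)$ is \emph{trivial} if it lies in the $E(R)$-orbit of the point $p_0$ given by $v=(1,0,\dots,0)$, $w=0$ and $u=(\phi(0),0,\dots,0)$.

\subsection{Patching}
\begin{lemma}
\label{lemm:patch}
\begin{enumerate}[(i)]
\item Let $A\to B$ be a flat morphism of $k$-algebras, and $f\in A$ such that $A/f\simeq B/f$. Then $E(B)\times E(A_f)\to E(B_f)$, $(\beta,\alpha)\mapsto\beta\alpha$, is surjective.
\item Let $R$ be a domain, and $p\in\Sigma(R[t])$. If $p$ is trivial over $R_\mathfrak{m}[t]$ for every maximal ideal $\mathfrak{m}$, then $p\in E(R[t])\cdot p(0)$.
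\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Phi$ be a family and $n\geq0$. In the variables $z,y,f$, consider
\[
\Psi(z,y,f)=\Phi(z/f^n+f^Ny)\,\Phi(z/f^n)^{-1}.
\]
For $N=0$, this automorphism and its inverse are congruent to the identity modulo $y$. Hence for $N\gg0$ they involve no denominators, and $\Psi$ is a family.

(i): An element of $E(B_f)$ has the form $\Phi(b/f^n)$ with $b\in B^m$. Write $b=a+f^{n+N}y$ with $a\in A^m$ and $y\in B^m$. Then $\Phi(b/f^n)=\Psi(a,y,f)\,\Phi(a/f^n)$.

(ii): The elements $a\in R$ such that $p(t+ay)\in E(R[t,y])\cdot p(t)$ form an ideal $I$. Given $\mathfrak{m}$, there is $f\notin\mathfrak{m}$ such that $p=\Phi(b(t)/f^n)p_0$ over $R_f[t]$, with $b\in R[t]^m$. Write $b(t+f^{n+N}y)=b(t)+f^{n+N}b'$. Then $p(t+f^{n+N}y)=\Psi(b,b',f)p(t)$, so that $f^{n+N}\in I$. Hence $1\in I$, and we set $y=-t$.
\end{proof}

\subsection{Homotopy invariance}
\begin{lemma}
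\label{lemm:semilocal}
A point $(v,w,u)\in\Sigma(R)$ is trivial if only finitely many maximal ideals of $R$ contain $v_1$.
\end{lemma}
\begin{proof}
We use the following families, where $z$ is the parameter, $i\neq j$, and the coordinates not mentioned are unchanged.
\begin{enumerate}[(a)]
\item $v_i\mapsto v_i+zv_j$ and $u_j\mapsto u_j-zu_i$, with $z\in\Aa^1$.
\item $u_i\mapsto u_i+v_jz$ and $u_j\mapsto u_j-v_iz$, with $z\in\Aa^r$.
\item $w\mapsto w+v_jz$ and $u_j\mapsto u_j+\big(\phi(w+v_jz)-\phi(w)\big)/v_j$, with $z\in W$.
\item $v_j\mapsto v_j+(-1)^jz\det(u_2,\dots,\widehat{u_j},\dots,u_{r+2})$ for all $2\leq j\leq r+2$, with $z\in\Aa^1$.
\end{enumerate}
Over a field in which $v_1=0$, we can make $v_2$ non-zero using families which preserve $v_1$. If $v\neq0$, use (a). If $v=0$, then $w\in X$ and $d\phi_w$ is surjective. So by (c) we can make $u_3,\dots,u_{r+2}$ a basis, and then apply (d).

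By the Chinese remainder theorem, we may do this simultaneously modulo all maximal ideals containing $v_1$. Then $v_1,v_2$ generate the unit ideal. Using (a), we reach $v_3=1$, and then $v=(1,0,\dots,0)$. Finally (c) gives $w=0$, and (b) gives $u_j=0$ for $j>1$.
\end{proof}

\begin{lemma}
\label{lemm:invariance}
Let $\mathbf{F}(R)=\Sigma(R)/E(R)$. If $R$ is a smooth $k$-algebra, then $\mathbf{F}(R)\to\mathbf{F}(R[t])$ is bijective.
\end{lemma}
\begin{proof}
The functor $\mathbf{F}$, pointed by $p_0$, has the following three properties.

First, it commutes with filtered colimits.

Second, $\mathbf{F}(L[t_1,\dots,t_n])$ is a point for every field $L\supset k$. For $n=0$ this is Lemma~\ref{lemm:semilocal}. In general we may assume that the given point $p$ takes the value $p_0$ at the origin, so that $v_1\neq0$. After a change of variables, $v_1$ is monic in $t_n$ up to a scalar. By Lemmas~\ref{lemm:semilocal} and~\ref{lemm:patch}(ii), the point $p$ is equivalent to its restriction to $t_n=0$, and we use induction.

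Third, in the situation of Lemma~\ref{lemm:patch}(i), the kernel of $\mathbf{F}(A)\to\mathbf{F}(A_f)$ surjects onto that of $\mathbf{F}(B)\to\mathbf{F}(B_f)$. Indeed, if $p\in\Sigma(B)$ equals $\beta\alpha p_0$ over $B_f$, then $\beta^{-1}p$ and $\alpha p_0$ glue to a point of $\Sigma(A)$.

By a theorem of Colliot-Th\'el\`ene and Ojanguren \cite[Th\'eor\`eme~1.1]{CTO}, these properties imply that $\mathbf{F}(\Oc[t])\to\mathbf{F}(L(t))$ has trivial kernel, whenever $\Oc$ is a local ring of a smooth variety, with fraction field $L$. So $\mathbf{F}(\Oc[t])$ is a point. Applying Lemma~\ref{lemm:patch}(ii) on each component of $\Spec R$, we obtain surjectivity. Injectivity follows by setting $t=0$.
\end{proof}

\subsection{Homotopy classes}
\begin{proposition}
\label{prop:naive}
For every smooth $k$-algebra $R$, the natural map
\[
\Sigma(R)/E(R)\to\Hom_{\mathcal{H}(k)}(\Spec R,\Sigma)
\]
is bijective.
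\end{proposition}
\begin{proof}
Let $\Delta^\bullet$ be the algebraic simplices. Consider the simplicial set $\Sc(R)=\Sigma(R[\Delta^\bullet])$ and the simplicial group
\[
\Gc(R)=\{\gamma\in E(R[\Delta^\bullet][s]):\gamma(0)=\id\}.
\]
The latter is contractible, through $\gamma(s)\mapsto\gamma(ts)$. It acts on $\Sc(R)$ via $\gamma(1)$, and every $\Phi(\rho)$ is the value at $1$ of $\Phi(s\rho)$. By Lemma~\ref{lemm:invariance}, the quotient is the constant simplicial set $\mathbf{F}(R)$. Thus $\Sc(R)$ is a disjoint union of homogeneous spaces under $\Gc(R)$, and $\pi_0\Sc(R)=\mathbf{F}(R)$. It also follows that
\[
\Gc(R)\times\Sc(R)\to\Sc(R)\times\Sc(R),\qquad(\gamma,x)\mapsto(x,\gamma x),
\]
is a Kan fibration, whose source is a path object for $\Sc(R)$.

By \cite[Remark~2.1.2 and Proposition~2.1.3]{AHW}, the set $\pi_0\Sc(R)$ computes morphisms in $\mathcal{H}(k)$ provided that $\Sc$ satisfies affine Nisnevich excision. This means that for $A\to B$ an \'etale morphism of smooth algebras with $A/f\simeq B/f$, the simplicial set $\Sc(A)$ is the homotopy fibre product of $\Sc(A_f)$ and $\Sc(B)$ over $\Sc(B_f)$. By the above, this homotopy fibre product is
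\[
\mathcal{P}=\{(x,y,\gamma)\in\Sc(A_f)\times\Sc(B)\times\Gc(B_f):y=\gamma x\}.
\]
The product map $\Gc(B)\times\Gc(A_f)\to\Gc(B_f)$ is surjective. Indeed we may write $\gamma=\beta\alpha$ by Lemma~\ref{lemm:patch}(i), and replace $\beta,\alpha$ by $\beta\beta(0)^{-1},\alpha(0)^{-1}\alpha$. This map is a quotient by a subgroup, hence a Kan fibration, and its source and target are contractible. Its pullback to $\mathcal{P}$ is therefore a weak equivalence, with source
\[
\{(x,y,\beta,\alpha):\beta^{-1}y=\alpha x\}\simeq\Sc(A)\times\Gc(B)\times\Gc(A_f).
\]
Hence $\Sc(A)\to\mathcal{P}$ is a weak equivalence.
\end{proof}

\begin{thebibliography}{ADWW26}
\bibitem[AD{\O}23]{ADO}
A.~Asok, A.~Dubouloz, and P.~A. {\O}stv{\ae}r. Geometric models for algebraic suspensions. {\em Int. Math. Res. Not.}, 2023.

\bibitem[ADWW26]{ADWW}
A.~Asok, A.~Dubouloz, M.~Wendt, and T.~Wittich. On biregular cancellation: reconsidering the theorem economy. {\em Preprint}, 2026. \texttt{arXiv:2612.13509}.

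\bibitem[AHW18]{AHW}
A.~Asok, M.~Hoyois, and M.~Wendt. Affine representability results in $\Aa^1$-homotopy theory, II: Principal bundles and homogeneous spaces. {\em Geom. Topol.}, 22(2):1181--1225, 2018.

\bibitem[Asa87]{Asa87}
T.~Asanuma. Polynomial fibre rings of algebras over Noetherian rings. {\em Invent. Math.}, 87:101--127, 1987.

\bibitem[Asa99]{Asa99}
T.~Asanuma. Non-linearizable algebraic $k^*$-actions on affine spaces. {\em Invent. Math.}, 138:281--306, 1999.

\bibitem[Bac18]{Bachmann}
T.~Bachmann. On the conservativity of the functor assigning to a motivic spectrum its motive. {\em Duke Math. J.}, 167:1525--1571, 2018.

\bibitem[BS83]{BS}
S.~Bloch and V.~Srinivas. Remarks on correspondences and algebraic cycles. {\em Amer. J. Math.}, 105:1235--1253, 1983.

\bibitem[CS10]{CS}
D.~Cartwright and T.~Steger. Enumeration of the 50 fake projective planes. {\em C. R. Math. Acad. Sci. Paris}, 348:11--13, 2010.

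\bibitem[CTO92]{CTO}
J.-L. Colliot-Th\'el\`ene and M.~Ojanguren. Espaces principaux homog\`enes localement triviaux. {\em Publ. Math. IH\'ES}, 75:97--122, 1992.

\bibitem[CTSS83]{CTSS}
J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, and C.~Soul\'e. Torsion dans le groupe de Chow de codimension deux. {\em Duke Math. J.}, 50:763--801, 1983.

\bibitem[EN11]{EN}
H.~Esnault and J.~Nicaise. Finite group actions, rational fixed points and weak N\'eron models. {\em Pure Appl. Math. Q.}, 7(4):1209--1240, 2011.

\bibitem[GKMS13]{GKMS}
S.~Galkin, L.~Katzarkov, A.~Mellit, and E.~Shinder. Minifolds and phantoms. 2013. \texttt{arXiv:1305.4549}.

\bibitem[GP99]{GP}
R.~V. Gurjar and C.~R. Pradeep. $\Qq$-homology planes are rational, III. {\em Osaka J. Math.}, 36:259--335, 1999.

\bibitem[Gul25]{Gul}
V.~Guletski\u{\i}. Bloch's conjecture on surfaces of general type with $p_g=0$. {\em Preprint}, 2025.

\bibitem[Hau15]{Haution}
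O.~Haution. On rational fixed points of finite group actions on the affine space. 2015. \texttt{arXiv:1507.04582}.

\bibitem[Jon71]{Jones}
L.~Jones. The converse to the fixed point theorem of P.~A.~Smith, I. {\em Ann. of Math. (2)}, 94:52--68, 1971.

\bibitem[KZ99]{KZ}
S.~Kaliman and M.~Zaidenberg. Affine modifications and affine hypersurfaces with a very transitive automorphism group. {\em Transform. Groups}, 4:53--95, 1999.

\bibitem[MV99]{MV}
F.~Morel and V.~Voevodsky. $\Aa^1$-homotopy theory of schemes. {\em Publ. Math. IH\'ES}, 90:45--143, 1999.

\bibitem[MVW06]{MVW}
C.~Mazza, V.~Voevodsky, and C.~Weibel. {\em Lecture notes on motivic cohomology}. Amer. Math. Soc., 2006.

\bibitem[Ope26a]{OAI-cancel}
OpenAI. An explicit failure of complex affine-space cancellation. {\em Preprint}, 2026. \url{https://github.com/openai/math}.

\bibitem[Ope26b]{OAI-Bloch}
OpenAI. Bloch's conjecture for surfaces with $p_g=0$. {\em Preprint}, 2026. \url{https://github.com/openai/math}.

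\bibitem[Ope26c]{OAI-H10}
OpenAI. Hilbert's tenth problem over the rational numbers. {\em Preprint}, 2026. \url{https://github.com/openai/math}.

\bibitem[Poo10]{Poonen}
B.~Poonen. Insufficiency of the Brauer--Manin obstruction applied to \'etale covers. {\em Ann. of Math. (2)}, 171:2157--2169, 2010.

\bibitem[PY07]{PY}
G.~Prasad and S.-K. Yeung. Fake projective planes. {\em Invent. Math.}, 168:321--370, 2007.

\bibitem[Qui76]{Quillen}
D.~Quillen. Projective modules over polynomial rings. {\em Invent. Math.}, 36:167--171, 1976.

\bibitem[Ser09]{Serre}
J.-P. Serre. How to use finite fields for problems concerning infinite fields. In {\em Arithmetic, geometry, cryptography and coding theory}, volume 487 of {\em Contemp. Math.}, pages 183--193. Amer. Math. Soc., 2009.

\bibitem[Sus77]{Suslin}
A.~A. Suslin. On the structure of the special linear group over polynomial rings. {\em Math. USSR Izv.}, 11:221--238, 1977.

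\bibitem[Tho97]{Thomason}
R.~W. Thomason. The classification of triangulated subcategories. {\em Compositio Math.}, 105:1--27, 1997.

\bibitem[Ull04]{Ullmo}
E.~Ullmo. Points rationnels des vari\'et\'es de Shimura. {\em Int. Math. Res. Not.}, (76):4109--4125, 2004.

\bibitem[Voe98]{Voe}
V.~Voevodsky. $\Aa^1$-homotopy theory. {\em Doc. Math.}, Extra Vol. ICM I:579--604, 1998.
\end{thebibliography}
\end{document}
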